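\documentclass[12pt]{article}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{theorem}
\usepackage{hyperref}

\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
{\theorembodyfont{\rmfamily}
\newtheorem{rmk}[thm]{Remark}
}

\newcommand{\qed}{\hfill \mbox{\raggedright \rule{.07in}{.1in}}}
\newenvironment{proof}{\vspace{1ex}\noindent{\bf Proof}\hspace{0.5em}}{\hfill\qed\vspace{1ex}}
\newenvironment{pfof}[1]{\vspace{1ex}\noindent{\bf Proof of #1}\hspace{0.5em}}{\hfill\qed\vspace{1ex}}

\newcommand{\R}{{\mathbb R}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cI}{{\mathcal I}}
\newcommand{\cJ}{{\mathcal J}}
\newcommand{\cQ}{{\mathcal Q}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cW}{{\mathcal W}}
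\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\osc}{\operatorname{osc}}

\title{The Bowen--Ruelle conjecture in dimension three: $C^2$ counterexamples, and exponential decay of correlations above $C^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We show that a $C^2$-generic volume-preserving Anosov flow on a closed three-manifold is mixing but does not have exponential decay of correlations. Hence the Bowen--Ruelle conjecture is false for $C^2$ flows. The smoothness is optimal: we also prove that every mixing three-dimensional Anosov flow of class $C^{2+\kappa}$ ($\kappa>0$) has exponential decay of correlations for all H\"older equilibrium states.
\end{abstract}

\section{Introduction}
\label{sec:intro}

For a mixing Anosov diffeomorphism, correlations decay exponentially for every equilibrium state with H\"older potential~\cite{Bowen75}. Bowen and Ruelle~\cite{BR75} developed the corresponding ergodic theory for flows, constructing SRB measures for $C^2$ attractors, and asked whether mixing is again exponentially fast. For Axiom~A flows the answer is no~\cite{Pollicott85,Ruelle83}, as is seen from suspensions of subshifts under locally constant roof functions. The assertion that the answer is yes for Anosov flows is known as the \emph{Bowen--Ruelle conjecture}.

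Following the stretched exponential bounds of Chernov~\cite{Chernov98}, exponential decay was proved by Dolgopyat~\cite{Dolgopyat98} when the stable and unstable foliations are $C^1$ and not jointly integrable, and by Liverani~\cite{Liverani04} for contact flows. It was later understood that one smooth foliation is enough~\cite{ABV16,AM16,AGY06,BV05,BW20}. In particular, Melbourne and Varandas~\cite[Theorem~1.2]{MV23} treat the SRB measure on any jointly nonintegrable Axiom~A attractor, assuming that the flow and the stable holonomies are $C^{1+\kappa}$.

In dimension three, there are results that need no hypothesis on the foliations but more derivatives of the flow. Tsujii~\cite{Tsujii18} proved exponential mixing for a $C^3$-open and dense set of volume-preserving Anosov flows. Tsujii and Zhang~\cite{TZ23} proved the conjecture for $C^\infty$ flows; their argument uses a large number of derivatives, depending on the rates of expansion and contraction. (See~\cite{KMNW} for $C^\infty$ time changes of hyperbolic geodesic flows in higher dimensions.)

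Here we determine exactly how much smoothness is needed.\footnote{By a $C^k$ flow we mean the flow of a $C^k$ vector field. Manifolds are connected.}
\begin{quote}
\emph{In dimension three, the Bowen--Ruelle conjecture is false for $C^2$ flows, and is true for $C^{2+\kappa}$ flows for every $\kappa>0$.}
\end{quote}

Given a flow $\phi_t$ with invariant probability measure $\mu$, write
\[
\rho_{v,w}(t)=\int v\,w\circ\phi_t\,d\mu-\int v\,d\mu\int w\,d\mu .
\]
Let $M$ be a closed three-manifold with a $C^\infty$ volume form $m$ of total mass one. Denote by $\cA^2$ the space of $C^2$ Anosov vector fields on $M$ that preserve $m$, with the $C^2$ topology.

\begin{thm} \label{thm:A}
For every vector field in a residual subset of $\cA^2$, the flow is mixing with respect to $m$, and there exist $v,w\in C^\infty(M)$ such that
\[
\limsup_{t\to\infty}e^{ct}|\rho_{v,w}(t)|=\infty\quad\text{for all $c>0$.}
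\]
\end{thm}

\begin{thm} \label{thm:B}
Let $\phi_t$ be a topologically mixing $C^{2+\kappa}$ Anosov flow, $\kappa>0$, on a closed three-manifold $M$, and let $\mu$ be the equilibrium state of a H\"older potential. For each $\eta\in(0,1)$ there exist $c,C>0$ such that
\[
|\rho_{v,w}(t)|\le Ce^{-ct}\|v\|_{C^\eta}\|w\|_{C^\eta}
\quad\text{for all $v,w\in C^\eta(M)$, $t>0$.}
\]
\end{thm}

The counterexamples are not confined to dimension three.

\begin{cor} \label{cor:high}
In every dimension $d\ge5$ there is a $C^2$ Anosov flow on a closed manifold, preserving a $C^2$ volume, that is mixing but not exponentially mixing.
\end{cor}

\begin{rmk}
(a) By Theorem~\ref{thm:A}, no volume-preserving Anosov flow in dimension three is $C^2$-robustly exponentially mixing. This includes the geodesic flow of a hyperbolic surface. In contrast, superpolynomial mixing holds on a $C^2$-open and dense set of Axiom~A flows~\cite{FMT07}.

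\vspace{1ex}\noindent
(b) For transitive Anosov flows in dimension three, mixing is equivalent to joint nonintegrability~\cite{Plante72}. Hence the hypothesis on holonomies in~\cite[Theorem~1.2]{MV23} cannot be removed, even for $C^2$ flows. Theorem~\ref{thm:A} also contradicts the statement for $C^2$ flows announced in the preprint~\cite[Theorem~C]{Araujo22}.

\vspace{1ex}\noindent
(c) We make no claim about flows smoother than $C^2$ in dimension four and higher.
\end{rmk}

\begin{rmk}
(a) To prove Theorem~\ref{thm:A}, we reproduce the mechanism of~\cite{Ruelle83} inside an Anosov flow. A $C^2$-small time change makes the roof function cohomologous to a locally constant function near an invariant set from which volume escapes very slowly. The class $C^2$ is critical because the mixed derivative in the stable and unstable directions is neither expanded nor contracted by an area-preserving return map. The obstruction that has to be avoided is a version of the cocycle of Foulon and Hasselblatt~\cite{FH03}. The extension step is in the spirit of Whitney's theorem and of the constructions of functions with prescribed gradient in~\cite{Alberti91,Balogh03}.

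\vspace{1ex}\noindent
(b) The proof of Theorem~\ref{thm:B} rests on the method of~\cite{Dolgopyat98}. From~\cite{Tsujii18,TZ23} we take three ideas: working at a scale that depends on the point, using recurrence to a set where the estimates are uniform, and separating flows according to whether a strong bundle is rough. The high-order polynomial approximations of~\cite{TZ23} are replaced by an exact formula for the temporal distance that involves only two derivatives. The regularity argument based on Journ\'e's lemma is replaced by an integral estimate (Lemma~\ref{lem:smooth}).
\end{rmk}

The time changes are constructed in Section~\ref{sec:change}, and Theorem~\ref{thm:A} and Corollary~\ref{cor:high} are deduced in Section~\ref{sec:proofA}. Section~\ref{sec:dolg} contains a Dolgopyat estimate for H\"older roof functions over subshifts of finite type. In Section~\ref{sec:proofB}, we verify its hypotheses and obtain Theorem~\ref{thm:B}.

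Throughout, $c$ and $C$ denote positive constants that may change from line to line, and $A\asymp B$ means $C^{-1}B\le A\le CB$.

\section{Time changes with eigenfunctions on large invariant sets}
\label{sec:change}

Let $X\in\cA^2$ be a $C^\infty$ vector field with flow $\phi_t$ and splitting $TM=E^s\oplus\R X\oplus E^u$. The flow is transitive and $m$ is its SRB measure. The bundles $E^{cs}=E^s\oplus\R X$ and $E^{cu}=E^u\oplus\R X$ are $C^{1+\kappa}$ for some $\kappa>0$~\cite{Hasselblatt94,HPS77}. Set $J_t=|D\phi_t|E^s|$. Since volume is preserved, $|D\phi_t|E^u|\asymp J_t^{-1}$.

For $U\subset M$, let $U_t=\{x:\phi_sx\in U\text{ for all }s\in[0,t]\}$. A compact invariant set $K$ has \emph{escape rate at most $\delta$} if for every neighbourhood $U$ of $K$ there exists $c>0$ such that $m(U_t)\ge ce^{-\delta t}$ for all $t\ge0$.

\begin{thm} \label{thm:change}
Let $\delta>0$. There is a compact invariant set $K$ with escape rate at most $\delta$ such that for every $\eps>0$ there exist a positive function $a\in C^\infty(M)$ and a $C^\infty$ diffeomorphism $\Phi$ of $M$ with the following properties.
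\begin{itemize}
\item[(i)] $\|a-1\|_{C^2}<\eps$, $\ \Phi^*m=am$, and $\|\Phi_*(X/a)-X\|_{C^2}<\eps$.
\item[(ii)] There exist $b>0$ and a $C^\infty$ function $F$ on a neighbourhood of $K$ such that $|F|=1$ and $(X/a)F=ibF$.
\end{itemize}
\end{thm}

\begin{rmk} \label{rmk:vol}
The time change $X/a$ preserves $am$, so $\Phi_*(X/a)$ preserves $m$. It belongs to $\cA^2$ when $\eps$ is small.
\end{rmk}

The rest of this section is devoted to the proof. After choosing $K$, we pass to a cross-section with return map $f$ and return time $\tau$. We approximate $d\tau$ first by $f^*\beta-\beta$ for a $1$-form $\beta$, and then by $d(h\circ f-h)$ for a function $h$. The remaining error is absorbed into the time change.

\paragraph{Choice of the invariant set}
Fix a $C^\infty$ $1$-form $\theta_0$ with $\theta_0(X)=1$. The Lie derivative $\omega=L_X\theta_0$ vanishes on $X$. Hence $\omega=\omega^s+\omega^u$, where $\omega^s$ and $\omega^u$ are $C^{1+\kappa}$ forms vanishing on $E^{cu}$ and $E^{cs}$ respectively.

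For a $2$-form $\Xi$, set $\langle\Xi\rangle=\Xi(e_u,e_s)$, where $e_u\in E^u$ and $e_s\in E^s$ are any vectors with $m(X,e_u,e_s)=1$. Then $\langle\phi_t^*\Xi\rangle=\langle\Xi\rangle\circ\phi_t$. Define the H\"older function
\[
\Psi=\langle d\omega^s\rangle:M\to\R .
\]

Cover $M$ by finitely many small balls. On each ball, choose a nowhere zero $C^{1+\kappa}$ form $\xi$ vanishing on $E^{cu}$, and normalise $e_u,e_s$ by $\xi(e_s)=1$. Write $\phi_t^*\omega^s=g_t\,\xi$. Then for $t\ge0$,
\begin{equation} \label{eq:gt}
|g_t|\le CJ_t,\qquad \big|dg_t|E^{cs}\big|\le CJ_t,\qquad |dg_t(e_u)-\Psi\circ\phi_t|\le CJ_t .
\end{equation}
Indeed, $g_t=\pm|e_s|\,J_t\cdot\omega^s(\hat e_s)\circ\phi_t$ where $\hat e_s$ is a unit stable vector. Along centre-stable leaves, $E^s$ is uniformly smooth, and $\phi_t$ and $\log J_t$ have derivatives bounded uniformly in $t\ge0$. This gives the first two estimates. The third holds because
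$\Psi\circ\phi_t=\langle d(g_t\xi)\rangle=dg_t(e_u)+g_t\langle d\xi\rangle$.

\begin{prop} \label{prop:mean}
$\int_M\Psi\,dm=0$.
\end{prop}

\begin{proof}
Parametrise local unstable arcs as integral curves of $e_u$. By~\eqref{eq:gt}, the integral of $\Psi\circ\phi_t$ over any subarc tends to zero as $t\to\infty$. Since $\Psi$ is bounded, $\Psi\circ\phi_t\to0$ weak-$*$ in $L^\infty$ of each arc. The conditional measures of $m$ on unstable arcs are absolutely continuous, so $\int\Psi\,dm=\int\Psi\circ\phi_t\,dm\to0$.
\end{proof}

\begin{prop} \label{prop:K}
For each $\delta>0$ there is a compact invariant set $K\neq M$, with escape rate at most $\delta$, such that
\begin{equation} \label{eq:bdd}
\sup_{x\in K,\;T\in\R}\Big|\int_0^T\Psi(\phi_tx)\,dt\Big|<\infty .
\end{equation}
\end{prop}

\begin{proof}
By~\cite{Bowen73,BR75}, the flow is a H\"older factor of a suspension over a mixing subshift of finite type $\Sigma$. Almost every point of $M$ has a unique preimage, and $m$ corresponds to the Gibbs measure $\nu$ of a H\"older potential $\varphi$ on $\Sigma$. Integrating $\Psi$ over the fibres of the suspension gives a H\"older function $\psi$ on $\Sigma$, with Birkhoff sums $\psi_k$. By Proposition~\ref{prop:mean}, $\int\psi\,d\nu=0$.

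Let $\eps>0$ be small. It suffices to find a closed invariant set $\Sigma'\ne\Sigma$ on which the $\psi_k$ are uniformly bounded, such that the $k$-cylinders meeting $\Sigma'$ have total measure at least $c_\eps e^{-C\eps k}$, with $C$ independent of $\eps$. We then take $K$ to be the image of the suspension over $\Sigma'$. Note that $\nu(\Sigma')=0$, so $K\neq M$.

Suppose that $\psi$ is not a coboundary. The pressure of $\varphi+t\psi$ is then strictly convex in $t$ with derivative zero at $t=0$~\cite{PP90}. Hence there are invariant measures, and therefore periodic orbits $O_\pm$, on which $\pm\psi$ has positive mean. Take $n$ large. Let $p_\pm$ be words read along $O_\pm$, of a common length $l\asymp\eps n$, on whose cylinders $\pm\psi_l\ge2\eps n$. Let $\cW$ be the set of words of length $n$ on whose cylinders $|\psi_n|\le\eps n$. By the ergodic theorem, these cylinders have total measure at least $\frac12$.

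A \emph{block} consists of a word from $\cW$ and one of the words $p_\pm$, each followed by a connecting word whose length depends only on $\Sigma$. The contribution of a block to the Birkhoff sums is $O(n)$ and has the sign of its word $p_\pm$. Form bi-infinite sequences of blocks in which the words from $\cW$ are arbitrary. Choose the signs successively, moving away from the origin in both directions, so that each block opposes the sum over the blocks between it and the origin. (That sum is determined by those blocks up to a bounded error.) Then all Birkhoff sums along these sequences are bounded by a constant depending only on $n$.

Let $\Sigma'$ be the closed invariant set generated by these sequences. The words $p_\pm$ occur with bounded gaps, so for large $n$ the set $\Sigma'$ omits a given third periodic orbit. By the Gibbs property, the cylinders determined by $k$ consecutive blocks have total measure at least $(C^{-1}e^{-C\eps n})^k$. This is the required bound once $n\ge1/\eps$.

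If $\psi$ is a coboundary, its Birkhoff sums are bounded everywhere. We use the same construction with any periodic orbit $O_+=O_-$, ignoring the signs.
\end{proof}

From now on $K$ is fixed, and constants may depend on $K$.

\paragraph{Averaging along the flow}
For a $C^1$ form $\beta$ defined near a compact set $Z$, let
\[
\|\beta\|_Z=\sup_Z|\beta|+\sup_Z|D\beta|+\operatorname{Lip}(\beta|_Z),
\]
computed from the coefficients of $\beta$ in a fixed finite atlas.

\begin{lemma} \label{lem:average}
For each $T\ge1$ there is a $C^1$ $1$-form $\theta_T$ on $M$ such that $\theta_T(X)=1$, the form $L_X\theta_T$ is $C^1$, and $\|L_X\theta_T\|_K\le C/T$.
\end{lemma}

\begin{proof}
Define
\[
\theta_T=\theta_0+\int_0^T\Big(1-\frac tT\Big)(\phi_t^*\omega^s-\phi_{-t}^*\omega^u)\,dt .
\]
Integration by parts gives
$L_X\theta_T=\frac1T\int_0^T(\phi_t^*\omega^s+\phi_{-t}^*\omega^u)\,dt$.
We show that $\|\int_0^T\phi_t^*\omega^s\,dt\|_K\le C$. The other term is treated by reversing time, since $\langle d\omega^u\rangle=X\langle d\theta_0\rangle-\Psi$ also satisfies~\eqref{eq:bdd}.

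Work in one of the balls above and set $G=\int_0^Tg_t\,dt$. By~\eqref{eq:gt}, $G$ and its derivative along $E^{cs}$ are bounded independently of $T$. It remains to prove that
\[
|G(y)-G(x)|\le Cd(x,y)\quad\text{for $x\in K$ and all $y\in M$ near $x$,}
\]
since this bounds both $DG$ on $K$ and the Lipschitz constant of $G|_K$. By the local product structure, we may suppose that $y$ is reached from $x$ by following $e_u$ for a time $l\ne0$.

Let $t_*$ be the first time at which the image of the unstable arc from $x$ to $y$ has unit length. For $t\le t_*$ the image has length $O(e^{-c(t_*-t)})$. By~\eqref{eq:gt} and H\"older continuity of $\Psi$,
\[
g_t(y)-g_t(x)=l\,\Psi(\phi_tx)+O\big(|l|e^{-c(t_*-t)}+|l|e^{-ct}\big).
\]
By~\eqref{eq:bdd}, the integral of this over $[0,\min\{t_*,T\}]$ is $O(|l|)$. By bounded distortion and preservation of volume, $J_{t_*}\asymp|l|$ on the arc. Hence $|g_t(x)|+|g_t(y)|\le C|l|e^{-c(t-t_*)}$ for $t\ge t_*$, and these times also contribute $O(|l|)$.
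\end{proof}

\paragraph{Construction of the cross-section}
Let $D$ be a finite disjoint union of small smooth closed disks, transverse to $X$, whose interiors meet every orbit. We identify $D$ with a subset of $\R^2$ in such a way that $i_Xm$ restricts to $\Omega=dz_1\wedge dz_2$. A \emph{$\rho$-chain} is a finite sequence of points in which consecutive points are at most $\rho$ apart.

\begin{prop} \label{prop:chain}
There exists $B\ge1$ such that, for all small $\rho$, every $\rho$-chain in $K\cap D$ has diameter at most $B\rho$.
\end{prop}

\begin{proof}
The forward orbit of any unstable arc is dense, so no such arc lies in $K$. By compactness, every unstable arc of unit length has a subarc of length $c$ at distance at least $c$ from $K$. Given an unstable arc of small length $l$, flow it forwards until it has unit length and pull back such a subarc. By bounded distortion and invariance of $K$, we obtain a subarc of length $cl$ such that the centre-stable disks of radius $c$ about its points miss $K$.

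Near $D$, take $C^1$ coordinates on the transversal in which the centre-unstable and centre-stable leaves are horizontal and vertical. We have shown that every horizontal segment of length $l$ is crossed by a vertical strip, of width $cl$ and extending a distance $c$ to either side, that misses $K$. Reversing time gives the same statement with the two directions exchanged. Hence each point of $D$ is surrounded by a rectangular frame of diameter at most $Cl$ and thickness $cl$ that misses $K$. If $l$ is a sufficiently large multiple of $\rho$, no $\rho$-chain in $K$ crosses this frame.
\end{proof}

In particular, $K\cap D$ is totally disconnected. Some compact set $D'\subset\operatorname{int}D$ meets every orbit with bounded gaps. Choose a relatively open and closed subset $Z$ of $K\cap D$ with $K\cap D'\subset Z\subset\operatorname{int}D$, and an open set $V\supset Z$ with $\overline V\subset\operatorname{int}D$ and $K\cap\overline V=Z$. The first return map $f$ to $V$ and the return time $\tau$ are $C^\infty$ near $Z$. Moreover $f^*\Omega=\Omega$, and $Z$ is a hyperbolic set for $f$.

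\begin{cor} \label{cor:beta}
For each $\eps>0$ there is a $C^\infty$ $1$-form $\beta$ on $D$ such that $\|d\tau-f^*\beta+\beta\|_Z<\eps$.
\end{cor}

\begin{proof}
Let $\beta$ be the restriction of $\theta_T$ to $D$. Since $f(z)=\phi_{\tau(z)}z$ and $\theta_T(X)=1$,
\[
(f^*\beta-\beta-d\tau)(z)=\int_0^{\tau(z)}(\phi_t^*L_X\theta_T)(z)|_{T_zD}\,dt .
\]
Orbits of points of $Z$ lie in $K$, so by Lemma~\ref{lem:average} this form has $\|\cdot\|_Z$-norm at most $C/T$. Take $T$ large and then approximate $\beta$ in the $C^1$ norm by a $C^\infty$ form.
\end{proof}

\paragraph{Construction of the coboundary}
For small $\rho$, let $\cQ(\rho)$ be the finite partition of $Z$ in which two points lie in the same element if they are joined by a $\rho$-chain in $Z$. Its elements have diameter at most $B\rho$ and are more than $\rho$ apart. For each $Q\in\cQ(\rho)$, choose a point $z_Q\in Q$ and a $C^\infty$ function $\chi_Q:\R^2\to[0,1]$ such that
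\begin{itemize}
\item $\chi_Q=1$ on the $\rho/8$-neighbourhood of $Q$, and $\chi_Q=0$ off the $\rho/4$-neighbourhood;
\item $|D\chi_Q|\le C\rho^{-1}$ and $|D^2\chi_Q|\le C\rho^{-2}$.
\end{itemize}
For fixed $\rho$ these functions have disjoint supports.

\begin{lemma} \label{lem:closed}
For each $\eps>0$ there is a $C^\infty$ function $h$, defined near $Z$, such that $\|d(\tau-h\circ f+h)\|_Z\le C\eps$. The constant $C$ is independent of $\eps$.
\end{lemma}

\begin{proof}
For $Q\in\cQ(\rho)$, let $(y_1,y_2)$ be positively oriented orthonormal coordinates centred at $z_Q$ whose first axis is the unstable direction of $f$ at $z_Q$. For a $C^\infty$ function $k$ defined near $Z$ and $\rho$ small, set
\[
\cS k=\sum_{Q\in\cQ(\rho)}k_Q\,dy_2,\qquad k_Q(y_1,y_2)=\chi_Q(y_1,y_2)\int_0^{y_1}k(t,y_2)\,dt .
\]
The operator $\cS=\cS_\rho$ is linear, and $d\cS k=k\Omega$ near $Z$. We claim that
\begin{equation} \label{eq:S}
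\limsup_{\rho\to0}\|(f^n)^*\cS k\|_{C^1(\R^2)}\le C\sup_Z|k|\quad\text{for each $n\ge0$,}
\end{equation}
where $C$ is independent of $n$ and $k$. (For small $\rho$ the form is supported close to $Z$, and we extend it by zero.)

Fix $n$ and $k$, and let $\rho\to0$. Then $|k_Q|=O(\rho)$ and $|Dk_Q|\le C\sup_Z|k|+O(\rho)$. Hence the form $k_Q\circ f^n\cdot(f^n)^*dy_2$ is $O(\rho)$, and its derivative is bounded by
\[
C\sup_Z|k|\;|Df^n(z)|\;|dy_2\circ Df^n(z)|+O(\rho),\qquad z=f^{-n}z_Q .
\]
Here $|Df^n(z)|$ is comparable to the unstable derivative of $f^n$ at $z$. The covector $dy_2\circ Df^n(z)$ annihilates the unstable direction, so its norm is comparable to the stable derivative. Since $f$ preserves area, the product is bounded independently of $n$. This proves~\eqref{eq:S}.

Now take $\beta$ from Corollary~\ref{cor:beta} and write $d\beta=k\Omega$. Since $(k\circ f-k)\Omega=d(f^*\beta-\beta-d\tau)$, we have $\sup_Z|k\circ f-k|\le C\eps$. For $L\ge1$, define
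\[
\gamma=\frac1L\sum_{n=0}^{L-1}(f^n)^*\cS(k\circ f^{-n}).
\]
Then $d\gamma=d\beta$ near $Z$, and
\[
f^*\gamma-\gamma=\frac1L\sum_{n=1}^{L}(f^n)^*\cS\big((k\circ f-k)\circ f^{-n}\big)
+\frac1L\Big\{(f^L)^*\cS(k\circ f^{-L})-\cS k\Big\}.
\]
Choose $L\ge\eps^{-1}\sup_Z|k|$, and then $\rho$ small. By~\eqref{eq:S}, $\|f^*\gamma-\gamma\|_{C^1(\R^2)}\le C\eps$.

The form $\beta-\gamma$ is closed near the totally disconnected set $Z$, so it equals $dh$ on a smaller neighbourhood. Finally,
$d(\tau-h\circ f+h)=(d\tau-f^*\beta+\beta)+(f^*\gamma-\gamma)$.
\end{proof}

\begin{lemma} \label{lem:extend}
Let $H$ be a $C^\infty$ function defined near $Z$ with $\|dH\|_Z<\eps$. There exists $R\in C_c^\infty(V)$ with $\|R\|_{C^2}\le C\eps$ such that, near $Z$, the function $H-R$ is locally constant with rational values. The constant $C$ is independent of $H$ and $\eps$.
\end{lemma}

\begin{proof}
Fix a small $\rho_0$, depending only on $Z$ and $V$, and set $\rho_j=2^{-j}\rho_0$. For $j\ge1$, each $Q\in\cQ(\rho_j)$ lies in a unique $\hat Q\in\cQ(\rho_{j-1})$. Define the affine functions
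\[
A_Q(z)=\big(dH(z_Q)-dH(z_{\hat Q})\big)(z-z_Q),
\]
omitting the term $dH(z_{\hat Q})$ when $j=0$, and set $R_j=\sum_{Q\in\cQ(\rho_j)}\chi_QA_Q$.

We have $|DA_Q|\le C\eps\rho_j$, so $|D^iR_j|\le C\eps\rho_j^{2-i}$ for $i=0,1,2$. Moreover, $D^2R_j$ vanishes outside $\{\rho_j/8\le\dist(\cdot,Z)\le\rho_j/4\}$, and each point lies in at most two of these sets. Hence $\|\sum_{j=0}^nR_j\|_{C^2}\le C\eps$ for all $n$.

Take $n$ so large that $H$ is defined and $|D^2H|\le\eps$ on the $2B\rho_n$-neighbourhood of $Z$. Set
\[
R=\sum_{j=0}^nR_j+\sum_{Q\in\cQ(\rho_n)}\chi_Q\cdot\big\{H-H(z_Q)-dH(z_Q)(\,\cdot-z_Q)\big\}.
\]
By Taylor's theorem, the last sum has $C^2$ norm at most $C\eps$. Near $Z$, the derivatives of the $R_j$ telescope and $dR=dH$. So $H-R$ is locally constant near $Z$, and takes finitely many values on $Z$. We make these values rational by adding to $R$ arbitrarily small multiples of bump functions that are locally constant near $Z$.
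\end{proof}

\begin{pfof}{Theorem~\ref{thm:change}}
Fix a flow box $V\times[0,t_0]$ with coordinates $(z,t)$, so that $X=\partial_t$ and $m=\Omega\wedge dt$. Fix $\chi\in C_c^\infty(V)$ equal to $1$ near $Z$, and $\zeta\in C_c^\infty(0,t_0)$ with $\int\zeta=1$.

Let $\eps'>0$. By Lemmas~\ref{lem:closed} and~\ref{lem:extend}, there exist $h$, $R$ and an integer $q\ge1$ such that $\|R\|_{C^2}<\eps'$ and
\begin{equation} \label{eq:lattice}
\tau-R-h\circ f+h\in q^{-1}{\mathbb Z}\quad\text{near $Z$.}
\end{equation}
Let $W(z)=\chi(z)\int_{-\infty}^{z_1}R(y,z_2)\,dy$. Both $W$ and $\partial_1W$ have $C^2$ norm $O(\eps')$, and $\partial_1W=R$ near $Z$. In the flow box, define
\[
\Phi(z,t)=\big(z_1-\zeta(t)W(z),\,z_2,\,t\big),\qquad a(z,t)=1-\zeta(t)\,\partial_1W(z).
\]
Elsewhere let $\Phi$ be the identity and $a=1$. For small $\eps'$, the map $\Phi$ is a diffeomorphism with $\Phi^*m=am$, and
\[
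\Phi_*(X/a)=\big\{a^{-1}\,(-\zeta'W,\,0,\,1)\big\}\circ\Phi^{-1}
\]
is $O(\eps')$-close to $X$ in the $C^2$ norm. This proves~(i).

Near $Z$, the flow $\phi_t'$ of $X/a$ has return map $f$ and return time $\tau-R$. For $z$ near $Z$ and $0\le t\le\tau(z)-R(z)$, set
\[
F(\phi'_tz)=\exp\{2\pi iq(t+h(z))\}.
\]
By~\eqref{eq:lattice}, the values at the two ends of these orbit segments match. Hence $F$ is well defined and $C^\infty$ near $K$, and (ii) holds with $b=2\pi q$.
\end{pfof}

\section{Proof of Theorem~\ref{thm:A}}
\label{sec:proofA}

For $n\ge1$, we say that a flow on $M$ with an invariant probability measure satisfies $(E_n)$ if
\[
|\rho_{v,w}(t)|\le ne^{-t/n}\|v\|_{C^n}\|w\|_{C^n}\quad\text{for all $v,w\in C^\infty(M)$, $t\ge0$.}
\]

\begin{prop} \label{prop:slow}
In Theorem~\ref{thm:change}, suppose that $2\delta<1/(n(2n+1))$ and $\eps<\frac12$. Then $(E_n)$ fails for $X/a$ with the measure $am$, and for $\Phi_*(X/a)$ with the measure $m$.
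\end{prop}

\begin{proof}
The two flows are $C^\infty$ conjugate. If either satisfies $(E_n)$, then the flow $\phi_t'$ of $X/a$ with the measure $m'=am$ satisfies
$|\rho_{v,w}(t)|\le Ce^{-t/n}\|v\|_{C^n}\|w\|_{C^n}$ for all complex-valued $v,w\in C^\infty(M)$.

Choose a $C^\infty$ function $\chi\ge0$, supported in the domain of $F$ and equal to $1$ on a neighbourhood $U$ of $K$. For integers $k$, let $v_k=\chi F^k$. Then $\|v_k\|_{C^n}\le C(1+|k|)^n$. Also $|\int v_k\,dm'|\le C/(1+|k|)$, because $\int(X/a)v_k\,dm'=0$. For $N\ge1$, consider
\[
\begin{split}
I&=\frac1{N^2}\sum_{j,k=1}^Ne^{-i(j-k)bt}\int\overline{v_{j-k}}\;v_{j-k}\circ\phi_t'\,dm'\\
&=\int\chi\;\chi\circ\phi_t'\;\Big|\frac1N\sum_{k=1}^N\big(e^{-ibt}\,\overline F\;F\circ\phi_t'\big)^k\Big|^2dm' .
\end{split}
\]
The first expression gives $I\le CN^{-1}+CN^{2n}e^{-t/n}$. In the second, the integrand is nonnegative. It equals $1$ on $U_{2t}$, since $a>\frac12$ and so the $\phi'$-orbits of points of $U_{2t}$ stay in $U$ up to time $t$. Hence $I\ge ce^{-2\delta t}$.

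Taking $N=\lceil e^{t/(n(2n+1))}\rceil$, we obtain $e^{-2\delta t}\le Ce^{-t/(n(2n+1))}$ for all $t>0$. This contradicts the choice of $\delta$.
\end{proof}

\begin{pfof}{Theorem~\ref{thm:A}}
The space $\cA^2$ is open in a separable Banach space, and $C^\infty$ vector fields are dense in it~\cite{Zuppa79}. For each $n$, the set of $X\in\cA^2$ satisfying $(E_n)$ is closed. By Theorem~\ref{thm:change}, Remark~\ref{rmk:vol} and Proposition~\ref{prop:slow}, it has empty interior. Hence a generic $X\in\cA^2$ satisfies none of the conditions $(E_n)$.

Fix such an $X$, and suppose that $\rho_{v,w}$ decays exponentially for each pair $v,w\in C^\infty(M)$. The Fr\'echet space $C^\infty(M)\times C^\infty(M)$ is then the union over $k\ge1$ of the closed sets
\[
\{(v,w):|\rho_{v,w}(t)|\le ke^{-t/k}\text{ for all $t\ge0$}\}.
\]
By Baire's theorem, one of these has nonempty interior. By bilinearity, $(E_n)$ holds for some $n$, which is a contradiction. This gives the required observables.

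It remains to see that mixing is generic. A flow in $\cA^2$ that is not mixing is a suspension with constant roof function~\cite{Anosov67,Plante72}, so any two of its periods have rational ratio. Near a given vector field, two chosen periodic orbits persist, and the ratio of their periods is continuous. This ratio is not constant on any open set. Indeed, starting from a $C^\infty$ vector field, the formulas for $a$ and $\Phi$ in the proof of Theorem~\ref{thm:change} can be applied in a small flow box meeting just one of the orbits, changing just one of the periods. Hence the ratio is irrational on a residual set.
\end{pfof}

\begin{pfof}{Corollary~\ref{cor:high}}
Let $X$ generate the suspension, on a manifold $M$, of a hyperbolic automorphism $A\in SL(2,{\mathbb Z})$ of $\T^2$. Consider the vector fields $X/a$ for positive $a\in C^2(M)$, each with the normalised measure $am$. Theorem~\ref{thm:change} and Proposition~\ref{prop:slow} apply to $X/a$ whenever $a$ is $C^\infty$. The argument above therefore gives $a\in C^2(M)$ such that $X/a$ has two periods with irrational ratio, and such that some pair of $C^\infty$ observables does not have exponential decay of correlations.

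Let $A'$ be a hyperbolic automorphism of $\T^{d-3}$. The suspension of $A\times A'$ fibres over $M$. Change its time by the lift of $a$. The result is a $C^2$ volume-preserving Anosov flow having the flow of $X/a$ as a smooth factor, so it is not exponentially mixing. Since $A'$ has a fixed point, it still has two periods with irrational ratio, so it is mixing.
\end{pfof}

\section{A Dolgopyat estimate for H\"older roof functions}
\label{sec:dolg}

This section and the next do not use Sections~\ref{sec:change} and~\ref{sec:proofA}, and the notation starts afresh.

Let $\sigma:\Sigma\to\Sigma$ be the shift on the space of one-sided paths $x=x_0x_1\cdots$ in a finite irreducible aperiodic directed graph. The \emph{symbols} are the edges. A \emph{word} $w$ is a finite path; it has length $|w|$ and defines a cylinder $[w]$. A \emph{past} is a left-infinite path $z=\cdots z_{-2}z_{-1}$, and we write $z^j=z_{-j}\cdots z_{-1}$. All concatenations are understood to be admissible. Let $x\wedge y$ be the longest common initial word of $x,y\in\Sigma$.

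Fix $\theta\in(0,1)$. Let $F_\theta$ be the space of functions that are Lipschitz for the metric $\theta^{|x\wedge y|}$, with its usual norm $\|\cdot\|$. Let $r\in F_\theta$ be real-valued, with Birkhoff sums $r_n$. Let $\nu$ be the Gibbs measure of a potential $\log p\in F_\theta$, normalised by $\sum_\alpha p(\alpha x)=1$. For $s=a+ib$, define
\[
L_sv(x)=\sum_\alpha p(\alpha x)e^{-sr(\alpha x)}v(\alpha x).
\]

For $x,y\in\Sigma$ with $x_0=y_0$ and a past $z$, set
\[
\Delta_z(x,y)=\sum_{j\ge1}\{r(z^jx)-r(z^jy)\}.
\]
The size of the temporal distance on a word $w$ is measured by
\[
D(w)=\sup\big\{|\Delta_z(x,y)-\Delta_{z'}(x,y)|:x,y\in[w],\ z,z'\text{ pasts}\big\}.
\]
A positive function $G$ on nonempty words is called a \emph{gauge} if there exist $C\ge1$ and $\rho\in(0,1)$ such that
\begin{itemize}
\item[(i)] $D(w)\le CG(w)$ for all $w$;
\item[(ii)] if $w'$ is obtained by adding $l$ symbols to one end of $w$, then $G(w')\le C\rho^lG(w)$, and moreover $G(w')\ge C^{-1}G(w)$ when $l=1$.
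\end{itemize}
We call $w$ \emph{$\eps$-good} if $D(w)\ge\eps G(w)$. Our nonintegrability condition asks for many good words along typical sequences.
\begin{itemize}
\item[(UNI)] There exists $\delta>0$ such that for every $\delta'>0$ there are $\eps,c,C>0$ with the following property. For each $N\ge1$ and each $x$ outside a set of measure at most $Ce^{-cN}$, there are sets of integers $\cI\subset[0,N/2]$ and $\cJ\subset[0,N]$, with $\#\cI\ge\delta N$ and $\#\cJ\ge(1-\delta')N$, such that $x_i\cdots x_{j-1}$ is $\eps$-good whenever $i\in\cI$, $j\in\cJ$ and $j-i\ge C$.
\end{itemize}

\begin{thm} \label{thm:dolg}
Suppose that there is a gauge satisfying (UNI). Then there exist $a_0,b_0,A,c,C>0$ such that
\[
\|L_s^n\|\le C|b|^Ae^{-cn}\quad\text{for all $|a|\le a_0$, $|b|\ge b_0$, $n\ge1$.}
\]
\end{thm}

We prove this in several steps. Throughout, $|a|\le1$ and $|b|$ is large, and constants are independent of $s$.

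\paragraph{Choice of scale}
Replace $G(w)$ by a constant multiple of $\sup\rho^{|w|-|w'|}G(w')$, where the supremum is over words $w'$ containing $w$. This changes $G$ by a bounded factor, so it does not affect (UNI). We may therefore suppose that, for some $\rho_0>0$,
\begin{equation} \label{eq:gauge}
D\le G,\qquad \rho_0G(w)\le G(w')\le\rho G(w)\quad\text{for $w'=\alpha w$ and $w'=w\alpha$.}
\end{equation}

The \emph{tile} of $x\in\Sigma$ is the shortest initial word $w$ of $x$ with $|b|G(w)\le1$. It satisfies $|b|G(w)>\rho_0$ and $|w|\asymp\log|b|$. Write $x\sim y$ if $x$ and $y$ have the same tile. Fix $\gamma\in(0,1]$ with $\rho_0^\gamma\ge\theta$, and for $x\sim y$ define
\[
d(x,y)=\big(|b|G(x\wedge y)\big)^\gamma\le1,
\]
with $d(x,x)=0$. If $x\sim y$, then $\alpha x\sim\alpha y$ and
\begin{equation} \label{eq:d}
d(\alpha x,\alpha y)\le\rho^\gamma d(x,y),\qquad \theta^{|x\wedge y|}\le C|b|^{-\gamma}d(x,y).
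\end{equation}

Let $K=7/(1-\rho^\gamma)$. The cone $\cC_b$ consists of pairs $(u,v)$ of functions on $\Sigma$ such that $u>0$, $|v|\le u$, and
\[
|\log u(x)-\log u(y)|\le d(x,y),\qquad
|v(x)-e^{-ib\Delta_z(x,y)}v(y)|\le Kd(x,y)u(x)
\]
for all $x\sim y$ and all pasts $z$. For such a pair, $Y=v/u$ satisfies
\begin{equation} \label{eq:cov}
|Y(x)-e^{-ib\Delta_z(x,y)}Y(y)|\le(K+2)d(x,y).
\end{equation}

Given $(u,v)\in\cC_b$ and $\eta>0$, define
\[
V=e^{-ibr}\frac vu,\qquad \hat V=\frac{L_sv}{L_au},\qquad Q=1-|V|^2+|V-\hat V\circ\sigma|^2\in[0,5],
\]
and
\[
u'=L_a\big((1-\eta Q)u\big),\qquad v'=L_sv .
\]
The function $Q$ records the cancellation that occurs in a single step.

\begin{lemma}[Invariance of the cone] \label{lem:cone}
There exists $\eta\in(0,\frac1{10})$ such that for all $(u,v)\in\cC_b$,
\begin{itemize}
\item[(a)] $(u',v')\in\cC_b$;
\item[(b)] $|Q(\alpha x)-Q(\alpha y)|\le Cd(x,y)$ whenever $x\sim y$;
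\item[(c)] $1-|V|\le Q$ and $|(v'/u')\circ\sigma-V|\le C\sqrt Q$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $x\sim y$, let $z$ be a past, and write $d=d(x,y)$. Given $\alpha$, choose a past $z'$ that can precede $\alpha$. Then
\[
r(\alpha x)-r(\alpha y)+\Delta_{z'}(\alpha x,\alpha y)=\Delta_{z'\alpha}(x,y),
\]
and $|b|\,|\Delta_{z'\alpha}(x,y)-\Delta_z(x,y)|\le|b|G(x\wedge y)\le d$. Since $|v(\alpha y)|\le3u(\alpha x)$, it follows that
\begin{equation} \label{eq:branch}
\big|(e^{-ibr}v)(\alpha x)-e^{-ib\Delta_z(x,y)}(e^{-ibr}v)(\alpha y)\big|\le(K\rho^\gamma+3)\,d\,u(\alpha x).
\end{equation}
By~\eqref{eq:d}, the values of the weight $pe^{-ar}$ at $\alpha x$ and $\alpha y$ have ratio $1+O(|b|^{-\gamma}d)$. Summing over $\alpha$, we obtain for large $|b|$ that
\begin{equation} \label{eq:sum}
\begin{split}
|v'(x)-e^{-ib\Delta_z(x,y)}v'(y)|&\le(K\rho^\gamma+6)\,d\,L_au(x)=(K-1)\,d\,L_au(x),\\
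|\log L_au(x)-\log L_au(y)|&\le\tfrac12(1+\rho^\gamma)\,d .
\end{split}
\end{equation}
By~\eqref{eq:branch} and~\eqref{eq:sum}, both $x\mapsto V(\alpha x)$ and $\hat V$ satisfy~\eqref{eq:cov}, with the same phase factor. This proves~(b).

The number $\hat V(x)$ is the mean of the numbers $V(\alpha x)$ with weights proportional to $(pe^{-ar}u)(\alpha x)$. The corresponding mean of $Q(\alpha x)$ is $1-|\hat V(x)|^2$. Hence
\[
u'=\big\{1-\eta(1-|\hat V|^2)\big\}L_au .
\]
In particular, $u'\ge|\hat V|L_au=|v'|$ and $u'\ge(1-\eta)L_au$. The logarithm of the factor in braces changes by at most $C\eta d$ between $x$ and $y$. So (a) follows from~\eqref{eq:sum} when $\eta$ is small.

The first inequality in~(c) is clear. For the second, $v'/u'$ lies in the unit disk and is obtained by multiplying $\hat V$ by a real number that is at least $1$. Therefore
\[
|v'/u'-\hat V|\circ\sigma\le1-|\hat V|\circ\sigma\le1-|V|+|V-\hat V\circ\sigma|\le Q+\sqrt Q .
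\]
Adding $|V-\hat V\circ\sigma|\le\sqrt Q$ completes the proof.
\end{proof}

Let $v\in F_\theta$, $v\neq0$. Since $|\Delta_z(x,y)|\le C\theta^{|x\wedge y|}$, the pair $u_0\equiv C|b|\,\|v\|$, $v_0=v$ lies in $\cC_b$. Define $(u_{n+1},v_{n+1})=(u_n',v_n')$ inductively, and let $Q_n$ be the function $Q$ associated to $(u_n,v_n)$. Then $|L_s^Nv|\le u_N=u_0L_a^N\big(\prod_{n<N}(1-\eta Q_n\circ\sigma^n)\big)$, so
\begin{equation} \label{eq:path}
\int|L_s^Nv|\,d\nu\le C|b|\,\|v\|\,e^{|a|\,|r|_\infty N}\int\exp\Big\{-\eta\sum_{n=0}^{N-1}Q_n\circ\sigma^n\Big\}\,d\nu .
\end{equation}

\begin{lemma}[Cancellation] \label{lem:cancel}
For each $\eps>0$ there exist integers $l,l'\ge1$ and $c_0>0$, independent of $s$ and $v$, with the following property. If $j\ge l$ and $w$ is an $\eps$-good tile, then there is a word $w^-ww^+$ with $|w^-|=l$, $|w^+|=l'$ such that
\[
S_j:=\sum_{i=0}^{l-1}Q_{j-l+i}\circ\sigma^i\ge c_0\quad\text{on $[w^-ww^+]$.}
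\]
\end{lemma}

\begin{proof}
Choose $x,y\in[w]$ and pasts $z,\tilde z$ with
\begin{equation} \label{eq:phase}
\tfrac12\eps\rho_0\le|b|\,|\Delta_z(x,y)-\Delta_{\tilde z}(x,y)|\le1 .
\end{equation}
Suppose that $S_j<2c_0$ at all four points $z^lx$, $z^ly$, $\tilde z^lx$, $\tilde z^ly$. Write $Y_n=v_n/u_n$. Applying Lemma~\ref{lem:cone}(c) $l$ times,
\[
|Y_j(x)-e^{-ibr_l(z^lx)}Y_{j-l}(z^lx)|\le Cl\sqrt{c_0},\qquad |Y_j(x)|\ge1-Cl\sqrt{c_0},
\]
and similarly for $y$. Now apply~\eqref{eq:cov} to $Y_{j-l}$ at the points $z^lx$, $z^ly$ with the past $\cdots z_{-l-2}z_{-l-1}$. This gives
\[
|Y_j(x)-e^{-ib\Delta_z(x,y)}Y_j(y)|\le C(l\sqrt{c_0}+\rho^{\gamma l}).
\]
The same estimate holds with $\tilde z$ in place of $z$. Choosing $l$ large and then $c_0$ small, we contradict~\eqref{eq:phase}.

So $S_j\ge2c_0$ at one of the four points, say $z^lx$. Let $w^-=z^l$ and let $ww^+$ be an initial word of $x$. By Lemma~\ref{lem:cone}(b), $S_j$ varies by at most $Cl\rho^{\gamma l'}$ on $[w^-ww^+]$. This is less than $c_0$ for large $l'$.
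\end{proof}

To count how often these cylinders are visited, we use a standard martingale estimate.

\begin{prop} \label{prop:mart}
Let $l\ge1$ and $q\in(0,1]$. There exists $c>0$ with the following property. Let $(\cF_k)$ be a filtration, and let $E_k\in\cF_k$, $E_k'\in\cF_{k+l}$ be finitely many events such that $\nu(E_k'\,|\,\cF_k)\ge q$ on $E_k$. Then
\[
\nu\Big(\sum_k1_{E_k}\ge n,\ \sum_k1_{E_k'}\le cn\Big)\le e^{-cn}\quad\text{for all $n>0$.}
\]
\end{prop}

\begin{proof}
Choose $c$ with $e^{2cl}(1-q+qe^{-l})\le1$. The function $\exp\{l(2c1_{E_k}-1_{E_k'})\}$ is $\cF_{k+l}$-measurable, and its conditional expectation given $\cF_k$ is at most $1$. So the product of these functions over a residue class of $k$ modulo $l$ has mean at most $1$. By H\"older's inequality, $\exp\sum_k(2c1_{E_k}-1_{E_k'})$ has mean at most $1$. Now apply Markov's inequality.
\end{proof}

\begin{lemma}[$L^1$ contraction] \label{lem:L1}
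There exist $a_0,c,C>0$ such that
\[
\int|L_s^Nv|\,d\nu\le C|b|e^{-cN}\|v\|
\]
for all $v\in F_\theta$, $|a|\le a_0$ and $N\ge C\log|b|$.
\end{lemma}

\begin{proof}
Write the tile of $\sigma^jx$ as $x_j\cdots x_{T_j-1}$. If $T_j=T_{j+k}$, then $\rho_0\le\rho^k$ by~\eqref{eq:gauge}. Hence $j\mapsto T_j$ is at most $C_1$-to-one for some constant $C_1$. Apply (UNI) with $\delta'=\delta/(4C_1)$, and then apply Lemma~\ref{lem:cancel} with the resulting $\eps$. Take $N\ge C\log|b|$, so that tiles have length at most $N/2$.

Let $N_0(x)$ be the number of $j\in[l,N/2]$ for which the tile $w$ of $\sigma^jx$ is $\eps$-good. Let $N_1(x)$ be the number of these $j$ for which $w$ is preceded in $x$ by the word $w^-=w^-(j,w)$. Let $N_2(x)$ be the number of the latter for which $w$ is also followed by $w^+(j,w)$.

By (UNI), $N_0\ge\delta N/2$ outside a set of measure $Ce^{-cN}$. The event that $j$ is counted by $N_0$ is determined by $\sigma^jx$. Given $\sigma^jx$, the word $w^-$ precedes it with probability at least $(\min p)^l$. By Proposition~\ref{prop:mart}, with $j$ running downwards, $N_1\ge cN$ outside a set of measure $Ce^{-cN}$.

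Next, let $\cF_k$ be generated by $x_0,\dots,x_{k-1}$. Let $E_k\in\cF_k$ be the event that some $j$ counted by $N_1$ has $T_j=k$. Let $E_k'\in\cF_{k+l'}$ be the event that $E_k$ occurs and the least such $j$ is counted by $N_2$. By the Gibbs property, $\nu(E_k'\,|\,\cF_k)$ is bounded below on $E_k$. Also $\sum1_{E_k}\ge N_1/C_1$ and $\sum1_{E_k'}\le N_2$. By Proposition~\ref{prop:mart} again, $N_2\ge cN$ outside a set of measure $Ce^{-cN}$.

By Lemma~\ref{lem:cancel}, $\sum_{n<N}Q_n\circ\sigma^n\ge c_0N_2/l$. The result follows from~\eqref{eq:path} for $a_0$ small.
\end{proof}

\begin{pfof}{Theorem~\ref{thm:dolg}}
The Lasota--Yorke inequality and the spectral gap for $L_0$ (see~\cite{PP90}) give
\[
\|L_s^nv\|\le Ce^{C|a|n}\big(|b|\,|v|_\infty+\theta^n\|v\|\big),\qquad
|L_s^nv|_\infty\le e^{C|a|n}\Big(\int|v|\,d\nu+Ce^{-cn}\|v\|\Big).
\]
Let $N\ge C\log|b|$, and shrink $a_0$ as necessary. Applying the second inequality to $L_s^Nv$, and using the first together with Lemma~\ref{lem:L1}, we get $|L_s^{2N}v|_\infty\le C|b|e^{-cN}\|v\|$. The first inequality then gives $\|L_s^{3N}\|\le C|b|^2e^{-cN}$. This proves the theorem for $n\ge C\log|b|$. For smaller $n$ it follows from the first inequality on increasing $A$.
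\end{pfof}

\section{Proof of Theorem~\ref{thm:B}}
\label{sec:proofB}

Let $\phi_t$ and $\mu$ be as in Theorem~\ref{thm:B}. We decrease $\kappa>0$ whenever convenient. The bundles $E^s$, $E^u$ are $C^\kappa$. The bundles $E^{cs}$, $E^{cu}$ have codimension one and $D\phi_t$ is $C^{1+\kappa}$, so they are $C^{1+\kappa}$ by the $C^r$ section theorem~\cite{Hasselblatt94,HPS77}.

By~\cite{Ratner69,Ratner73}, there is a Markov family of rectangles, each a product of two closed arcs. We may take the rectangles to lie in smooth transverse disks. Identify each rectangle with $[0,1]^2$ using $C^{1+\kappa}$ coordinates $(u,s)$ in which centre-unstable leaves are horizontal and centre-stable leaves are vertical. The rectangles are the vertices of an irreducible graph whose edges are the branches of the return map $f$. We may suppose that the graph is aperiodic, by passing to returns to one cyclic class of vertices.

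The return time $\tau$ is H\"older cohomologous, on the two-sided shift, to a positive H\"older function $r$ of the future coordinates. The measure $\mu$ corresponds to a Gibbs measure $\nu$~\cite{BR75,PP90}. This places us in the setting of Section~\ref{sec:dolg} for all $\theta$ close to $1$.

We use the following standard fact~\cite{Dolgopyat98,Pollicott85} (see also~\cite[Section~3]{TZ23}): \emph{if the flow is mixing and the estimate in Theorem~\ref{thm:dolg} holds for all $\theta$ close to $1$, then the conclusion of Theorem~\ref{thm:B} holds.} (The Laplace transform of $\rho_{v,w}$ extends analytically to a strip with polynomial growth. The growth is absorbed by derivatives of the observables along the flow, and general H\"older observables are reached by approximation.) The conclusion of Theorem~\ref{thm:B} is unchanged by reversing time. Hence it suffices to find a gauge satisfying (UNI) for either $\phi_t$ or $\phi_{-t}$.

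\paragraph{A formula for the temporal distance}
The branch of $f^n$ along a word $w=w_1\cdots w_n$ has the form
\[
f^n(h_wu,s)=(u,g_ws),\qquad (u,s)\in[0,1]^2,
\]
where $h_w=h_{w_1}\circ\dots\circ h_{w_n}$ and $g_w=g_{w_n}\circ\dots\circ g_{w_1}$ are $C^{1+\kappa}$ embeddings of $[0,1]$ in itself. Let $\ell^u(w)$ and $\ell^s(w)$ be the lengths of their images, equal to $1$ for the empty word. By bounded distortion, $\ell^u$ and $\ell^s$ are multiplicative under concatenation up to a bounded factor, and the probability densities
\[
\hat h_w=|h_w'|/\ell^u(w),\qquad \hat g_w=|g_w'|/\ell^s(w)
\]
are uniformly bounded above and below. Fix $\lambda\in(0,1)$ such that $\ell^u(w)^\kappa+\ell^s(w)^\kappa\le C\lambda^{2|w|}$. Define
\[
A_k(w)=\ell^s(w_1\cdots w_k)\,\ell^u(w_{k+1}\cdots w_n),\qquad
E(w)=\sum_{k=0}^nA_k(w)\,\lambda^{\min\{k,n-k\}}.
\]
Thus $A_k$ is the area at time $k$ of the set of points following $w$. In particular, $A_0=\ell^u(w)$ and $A_n=\ell^s(w)$.

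Let $\tau_w(u,s)$ be the time taken to flow from $(h_wu,s)$ to $(u,g_ws)$.

\begin{prop} \label{prop:mixed}
For each edge $\alpha$, the derivative $\psi_\alpha=\partial_u\partial_s\tau_\alpha$ exists and is $C^\kappa$.
\end{prop}

\begin{proof}
On each branch, $\tau$ is $C^{2+\kappa}$ for the smooth structure of the disk. The form $\partial_s\tau\,ds$ is the composition of $d\tau$ with the projection onto the vertical direction along the horizontal one. It is therefore $C^{1+\kappa}$ for that smooth structure. Its exterior derivative is $\psi\,du\wedge ds$ with $\psi\in C^\kappa$. By Stokes' theorem on coordinate rectangles, $\partial_u\partial_s\tau=\psi$. Hence $\psi_\alpha(u,s)=h_\alpha'(u)\psi(h_\alpha u,s)$.
\end{proof}

Writing $w=w'w_kw''$, we obtain $\partial_u\partial_s\tau_w=\sum_{k=1}^n\psi_{w,k}$, where
\[
\psi_{w,k}(u,s)=\psi_{w_k}(h_{w''}u,g_{w'}s)\,h_{w''}'(u)\,g_{w'}'(s).
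\]
By Proposition~\ref{prop:mixed} and bounded distortion, $\tilde\psi_k(u,s)=\psi_{w,k}(u,s)/(\hat h_w(u)\hat g_w(s))$ satisfies
\begin{equation} \label{eq:osc}
|\tilde\psi_k|\le CA_k,\qquad \osc_u\tilde\psi_k\le CA_k\lambda^{2(n-k)},\qquad \osc_s\tilde\psi_k\le CA_k\lambda^{2k}.
\end{equation}

Let $\vartheta$ be the flow-invariant $1$-form that vanishes on $E^s\oplus E^u$ and equals $1$ on the generator of the flow. On each rectangle, $\vartheta=\xi\,du+\zeta\,ds$ with $\xi,\zeta\in C^\kappa$. Invariance gives $f^*\vartheta=\vartheta+d\tau$. In particular,
\begin{equation} \label{eq:zeta}
g_w'(s)\,\zeta(u,g_ws)=\zeta(h_wu,s)+\partial_s\tau_w(u,s).
\end{equation}
For intervals $I,J\subset[0,1]$, let $\Delta_w(I,J)$ be the integral of $\vartheta$ around the boundary of $h_wI\times J$, with the orientation coming from $I\times J$. Write $[\,\cdot\,]_I$ for the increment of a function over $I$. By~\eqref{eq:zeta},
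\begin{equation} \label{eq:formula}
\begin{split}
\Delta_w(I,J)=\int_Jg_w'(s)\,[\zeta(\cdot,g_ws)]_I\,ds&-\int_Ih_w'(u)\,[\xi(h_wu,\cdot)]_J\,du\\
&-\int_I\int_J\sum_{k=1}^n\psi_{w,k}\,ds\,du .
\end{split}
\end{equation}

The relation $f^*\vartheta=\vartheta+d\tau$ also shows that the integral of $\vartheta$ along a vertical segment is minus the sum of the increments of $\tau\circ f^k$, $k\ge0$. Similarly, its integral along a horizontal segment is the sum of the increments of $\tau\circ f^k$, $k<0$. So up to sign, $\Delta_w(I,J)$ is the alternating sum of $\tau$ over the full orbits of the four corners. This sum is unchanged when $\tau$ is replaced by $r$, and it then takes the form $\Delta_z(x,y)-\Delta_{z'}(x,y)$. Hence
\[
D(w)=\sup_{I,J}|\Delta_w(I,J)| .
\]

\begin{prop} \label{prop:gauge}
$G=D+E$ is a gauge.
\end{prop}

\begin{proof}
Condition~(i) is trivial. We check~(ii) for extensions $wv$ with $|v|=l$; extensions on the left are symmetric. We have $A_k(wv)\asymp A_k(w)\ell^u(v)$ for $k\le n$, and $A_{n+j}(wv)\asymp\ell^s(w)A_j(v)\le C\lambda^{2l}\ell^s(w)$ for $j\le l$. Hence $E(wv)\le C(1+l)\lambda^{2l}E(w)$, and $E(wv)\ge cE(w)$ when $l=1$.

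By~\eqref{eq:osc} and~\eqref{eq:formula}, there is a number $m_w$ such that
\[
\Delta_w(I,J)=m_w\int_I\hat h_w\int_J\hat g_w+O\big(E(w)|I|^\kappa|J|^\kappa\big).
\]
In particular, $|m_w|=D(w)+O(E(w))$. Since $\Delta_{wv}(I,J)=\pm\Delta_w(h_vI,J)$, it follows that $D(wv)\le C\lambda^{2l}G(w)$. It also follows that $D(wv)\ge cD(w)-CE(w)$ when $l=1$. Together with the estimates for $E$, this proves~(ii).
\end{proof}

\paragraph{A dichotomy}
The next lemma says that the temporal distance can be much smaller than expected only if it is differentiable in the unstable direction. The notion of a flat past in the proof is modelled on the templates of~\cite{Tsujii18,TZ23}. Consider the condition
\begin{itemize}
\item[(S)] There exist $M_0>0$ and a sequence of words $w$ with $|w|\to\infty$ such that $E(w)\le M_0\ell^s(w)$ and $D(w)/\ell^s(w)\to0$.
\end{itemize}

\begin{lemma} \label{lem:smooth}
Assume (S). Then for each rectangle and each interval $J\subset[0,1]$, there is a continuous function $\Delta'_J$ on $[0,1]$ with $|\Delta'_J|\le C$ such that
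\[
\oint_{\partial(I\times J)}\vartheta=\int_I\Delta'_J(u)\,du\quad\text{for all intervals $I\subset[0,1]$.}
\]
\end{lemma}

\begin{proof}
A past $z$ determines a rectangle and the point $s_z\in\bigcap_jg_{z^j}[0,1]$. By bounded distortion, $\hat h_{z^j}$ converges to a positive density $\hat h_z$, uniformly in $z$ and $u$. For $j\ge1$, define
\[
B_j(z)=\frac{\ell^u(z^j)}{\ell^s(z^j)},\qquad
t_j(z,u)=\frac{\psi_{z^j,1}(u,s)}{g_{z^j}'(s)}\quad\text{where $g_{z^j}s=s_z$.}
\]
These objects depend continuously on $z$. If $w=z^n$ and $g_ws=s_z$, then $\psi_{w,n+1-j}(u,s)=g_w'(s)\,t_j(z,u)$ for $j\le n$. Also $A_{n-j}(w)\asymp B_j(z)\ell^s(w)$. Hence~\eqref{eq:osc} gives
\begin{equation} \label{eq:tj}
\osc\big(t_j(z,\cdot)/\hat h_{z^n}\big)\le CB_j(z)\lambda^{2j}\quad\text{for $n\ge j$,}
\end{equation}
and the same bound holds with $\hat h_z$ in place of $\hat h_{z^n}$.

Call $z$ \emph{tame} if $N(z)=\sum_{j\ge1}B_j(z)\lambda^{2j}<\infty$. In that case
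\[
\Theta_z(u)=\sum_{j\ge1}\Big\{\frac{t_j(z,u)}{\hat h_z(u)}-\frac{t_j(z,0)}{\hat h_z(0)}\Big\}
\]
is continuous and $|\Theta_z|\le CN(z)$. Call $z$ \emph{flat} if it is tame and there is a constant $\beta$ such that
\begin{equation} \label{eq:flat}
\zeta(u,s_z)-\zeta(0,s_z)=\int_0^u(\Theta_z+\beta)\,\hat h_z\quad\text{for all $u\in[0,1]$.}
\end{equation}
Setting $u=1$ shows that $|\beta|\le C(1+N(z))$.

\vspace{1ex}\noindent
\emph{Step 1: There is a flat past.}
Pass to a subsequence of the words $w$ in (S) so that, for some past $z$ and each $j$, they eventually end in $z^j$. Write $n=|w|$. Since $E(w)\le M_0\ell^s(w)$, every past $\tilde z$ ending in $w$ satisfies
\begin{equation} \label{eq:dom}
B_j(\tilde z)\lambda^{2j}\le CM_0\lambda^j\quad\text{for $j\le n$.}
\end{equation}
In particular, $z$ is tame.

Apply~\eqref{eq:formula} with $I=[0,u]$ and $J=[0,1]$, and divide by $g_w(1)-g_w(0)=\pm\ell^s(w)$. The left-hand side tends to zero. The first term on the right tends to $\zeta(u,s_z)-\zeta(0,s_z)$. The second is the integral over $[0,u]$ of $\hat h_w$ times a function whose oscillation is at most $C\ell^u(w)^{1+\kappa}/\ell^s(w)\le CM_0\lambda^n$. The third is
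\[
-\int_0^1\Big(\int_0^u\sum_{j=1}^nt_j(z(s),\cdot)\Big)\hat g_w(s)\,ds,
\]
where $z(s)$ is a past ending in $w$ with $s_{z(s)}=g_ws$. For each $j$, the function $t_j(z(s),\cdot)/\hat h_w$ converges to $t_j(z,\cdot)/\hat h_z$, uniformly in $s$. Its oscillation is at most $CM_0\lambda^j$ by~\eqref{eq:tj} and~\eqref{eq:dom}. Hence there are constants $\beta_w$ such that
\[
\zeta(u,s_z)-\zeta(0,s_z)=\int_0^u(\Theta_z+\beta_w)\,\hat h_w+o(1)
\]
uniformly in $u$. Setting $u=1$ shows that the $\beta_w$ are bounded. A subsequential limit gives~\eqref{eq:flat}.

\vspace{1ex}\noindent
\emph{Step 2: If $z$ is flat, then so is $z\alpha$.}
Clearly $z\alpha$ is tame. Define $P\varphi=h_\alpha'\cdot\varphi\circ h_\alpha/g_\alpha'(s_z)$ for functions $\varphi$ on $[0,1]$. Differentiating~\eqref{eq:zeta} with $w=\alpha$ gives
\[
\partial_u\zeta(\cdot,s_{z\alpha})=t_1(z\alpha,\cdot)+P\big(\partial_u\zeta(\cdot,s_z)\big).
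\]
The operator $P$ maps $t_j(z,\cdot)$ to $t_{j+1}(z\alpha,\cdot)$, and maps $\hat h_z$ to a constant multiple of $\hat h_{z\alpha}$. Hence~\eqref{eq:flat} holds for $z\alpha$.

\vspace{1ex}\noindent
\emph{Step 3: Every tame past is flat.}
Let $z$ be flat and let $y$ be tame. Choose connecting words $v_n$ of bounded length and consider the pasts $y(n)=zv_ny^n$. They are flat by Step~2, and they converge to $y$. We have $B_j(y(n))=B_j(y)$ for $j\le n$, while
\[
\sum_{j>n}B_j(y(n))\lambda^{2j}\le CB_n(y)\lambda^{2n}(1+N(z))\to0 .
\]
Hence $N(y(n))$ is bounded and $\Theta_{y(n)}\to\Theta_y$ uniformly. Passing to a subsequential limit in~\eqref{eq:flat} shows that $y$ is flat.

\vspace{1ex}\noindent
\emph{Step 4: Integration over pasts.}
Fix a rectangle. All but countably many $s\in[0,1]$ equal $s_z$ for a unique past $z$, so we may regard $B_j$ and $N$ as functions of $s$. The set of $s$ for which $z^j=w$ has length $\ell^s(w)$. Therefore
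\[
\int_0^1B_j\,ds\le\sum_{|w|=j}\ell^u(w),
\]
and the right-hand side is the number of rectangles. Hence $\int_0^1N\,ds<\infty$. By Step~3, for almost every $s$ the function $\zeta(\cdot,s)$ is $C^1$, with $|\partial_u\zeta(\cdot,s)|\le C(1+N(s))$. By Fubini's theorem and dominated convergence,
\[
\Delta'_J(u)=\int_J\partial_u\zeta(u,s)\,ds-[\xi(u,\cdot)]_J
\]
has the required properties.
\end{proof}

We now verify (UNI) on each side of the dichotomy. We use the large deviation estimate for Gibbs measures~\cite{Young90}: given a continuous function and a fixed tolerance, the set on which its $N$th Birkhoff average differs from its mean by more than that tolerance has measure $O(e^{-cN})$.

\begin{prop} \label{prop:case1}
If (S) holds, then $\ell^u$ is a gauge satisfying (UNI).
\end{prop}

\begin{proof}
By Lemma~\ref{lem:smooth}, $D(w)\le C\ell^u(w)$. Condition~(ii) follows from bounded distortion. So $\ell^u$ is a gauge.

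Suppose that all the functions $\Delta'_J$ vanish. Any small quadrilateral formed from the two foliations can be cut into finitely many pieces that project along the flow into Markov rectangles. So the temporal distance vanishes identically, and $E^s$ and $E^u$ are jointly integrable. In dimension three this is incompatible with mixing~\cite{Plante72}.

Hence there exist $J$, $\eps>0$ and a word $v$ such that $|\Delta_J'|\ge\eps$ on $h_v[0,1]$, in the rectangle where $v$ starts. Every word beginning with $v$ is then $\eps$-good. Take $\cI=\{i\le N/2:\sigma^ix\in[v]\}$ and $\cJ=\{0,\dots,N\}$. By the large deviation estimate, (UNI) holds with $\delta=\nu([v])/4$.
\end{proof}

\begin{prop} \label{prop:case2}
If (S) fails for both $\phi_t$ and $\phi_{-t}$, then the gauge $G=D+E$ satisfies (UNI).
\end{prop}

\begin{proof}
Reversing time reverses words, exchanges $\ell^u$ and $\ell^s$, and preserves $D$ and $E$. So the hypothesis implies that for each $M_0$ there exists $\eps>0$ such that every sufficiently long word with
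\begin{equation} \label{eq:M0}
E(w)\le M_0\max\{\ell^u(w),\ell^s(w)\}
\end{equation}
is $\eps$-good. It remains to find enough words satisfying~\eqref{eq:M0}.

Let $\delta=\frac14$ and $\delta'\in(0,\frac14)$. Choose $\eps_1>0$ with $e^{2\eps_1}\lambda<1$. The function $\varphi(w)=\log(\ell^s(w)/\ell^u(w))$ satisfies $|\varphi(ww')-\varphi(w)-\varphi(w')|\le C_2$ for some constant $C_2$. By the subadditive ergodic theorem, $\varphi(x_0\cdots x_{l-1})/l$ converges in $L^1(\nu)$ to a constant $\bar\varphi$. Fix $l$ so large that the locally constant function
\[
\Gamma(x)=l^{-1}\big\{|\varphi(x_0\cdots x_{l-1})-l\bar\varphi|+C_2\big\}
\]
has mean less than $\eps_1\delta'/4$. Cutting a word into blocks of length $l$ in each of the $l$ possible ways and averaging, we obtain
\begin{equation} \label{eq:Gamma}
|\varphi(x_i\cdots x_{j-1})-(j-i)\bar\varphi|\le\sum_{k=i}^{j-1}\Gamma(\sigma^kx)+C_3,
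\end{equation}
where $C_3$ depends on $l$.

Outside a set of measure $Ce^{-cN}$, we have $\sum_{k=0}^N\Gamma(\sigma^kx)\le\eps_1\delta'N/2$. For such $x$, let $\cJ$ be the set of $j\in[0,N]$ such that the average of $\Gamma(\sigma^kx)$ is at most $\eps_1$ over every integer subinterval of $[0,N]$ containing $j$. By the Hardy--Littlewood maximal inequality, $\cJ$ omits at most $\delta'N$ integers. Let $\cI=\cJ\cap[0,N/2]$, so $\#\cI\ge\delta N$.

Let $w=x_i\cdots x_{j-1}$ with $i,j\in\cJ$, and let $n=|w|$. We have $A_k/A_0\asymp e^{\varphi(w_1\cdots w_k)}$ and $A_k/A_n\asymp e^{-\varphi(w_{k+1}\cdots w_n)}$. By~\eqref{eq:Gamma},
\[
A_k\le C\min\big\{A_0e^{(\eps_1+\bar\varphi)k},\ A_ne^{(\eps_1-\bar\varphi)(n-k)}\big\}
\le C\max\{A_0,A_n\}\,e^{2\eps_1\min\{k,n-k\}} .
\]
(For the last inequality, consider separately $|\bar\varphi|\ge\eps_1$ and $|\bar\varphi|<\eps_1$.) Multiplying by $\lambda^{\min\{k,n-k\}}$ and summing gives~\eqref{eq:M0}, with $M_0$ independent of $x$ and $N$.
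\end{proof}

\begin{pfof}{Theorem~\ref{thm:B}}
If (S) holds for $\phi_t$ or for $\phi_{-t}$, we apply Proposition~\ref{prop:case1} to that flow. Otherwise we apply Propositions~\ref{prop:gauge} and~\ref{prop:case2}. In each case, one of the two flows has a gauge satisfying (UNI). The result follows from Theorem~\ref{thm:dolg} and the standard fact recalled at the start of this section.
\end{pfof}

\end{document}
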